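\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\jx}{\langle\xi\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
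\numberwithin{equation}{section}

\title{Four viscous vortices with no inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We address the question whether vanishing viscosity selects one solution of
the Euler equations when the initial data are fixed and no force is applied.
For planar flows whose initial vorticity is a finite measure, we show that it
does not. We exhibit a sum of four Dirac masses for which the Navier-Stokes
solution, which is unique for each viscosity $\nu>0$, has no limit as
$\nu\to0$ after a finite time. Its limit points form a circle of distinct weak
solutions of the Euler equations, and the position on that circle is
proportional to $\log(1/\nu)$. The proof combines an energy estimate of Arnold
type, which isolates the first viscous correction to the motion of the vortices,
with a strongly unstable orbit of the four-vortex system, which amplifies that
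correction to order one.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Simulations of turbulent shear layers indicate that disturbances at very small
scales can alter the whole flow in a time that stays bounded as the Reynolds
number increases \cite{TBM}, a possibility that was anticipated by Lorenz
\cite{Lo}. Viscosity is itself such a disturbance. This casts doubt on the
widespread hope that, whenever the Euler equations have several solutions, the
physical one is singled out by the inviscid limit. The {\em selection problem}
asks whether that hope is justified: for fixed initial data and in the absence
of forcing, do the solutions of the Navier-Stokes equations converge as the
viscosity tends to zero, without extraction of a subsequence?

The problem takes a particularly clean form in the plane, where the viscous
solution is unique even for very singular data. We identify $\RR^2$ with $\CC$
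and we consider the vorticity equation
\begin{equation}\label{eq:NS}
  \partial_t\omega + u\cdot\nabla\omega \,=\, \nu\Delta\omega\,, \qquad
  u(x,t) \,=\, \frac{i}{2\pi}\int_{\RR^2}\frac{\omega(x',t)}{\bar x-\bar x'}\dd x'\,.
\end{equation}
For any $\nu>0$ and any finite measure $\omega^{in}$, equation \eqref{eq:NS} has
a unique solution $\omega^\nu\in C((0,\infty),L^1\cap L^\infty)$ that is bounded
in $L^1$ and converges weakly to $\omega^{in}$ as $t\to0$, see \cite{GG}. The
simplest singular data are
\begin{equation}\label{eq:data}
  \omega^{in} \,=\, \sum_{j=1}^N\Gamma_j\,\delta(\cdot-x_j)\,, \qquad
  \Gamma_j \,=\, 2\pi\gamma_j \,\neq\, 0\,,
\end{equation}
where the points $x_j$ are distinct. The corresponding inviscid model is the
point vortex system
\begin{equation}\label{eq:PV}
  \dot z_j \,=\, V_j(z) \,:=\, \sum_{k\neq j}\frac{i\gamma_k}{\bar z_j-\bar z_k}\,,
  \qquad j=1,\dots,N\,.
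\end{equation}
On the positive side of the selection problem we have the following result.

\begin{theorem}\label{thm:Ga}{\bf\cite{Ga}}
If the solution of \eqref{eq:PV} with $z_j(0)=x_j$ has no collision on $[0,T_1]$,
then $\omega^\nu(\cdot,t)\rightharpoonup\sum_j\Gamma_j\delta(\cdot-z_j(t))$ as
$\nu\to0$, for all $t\in[0,T_1]$.
\end{theorem}

We show here that selection nevertheless fails within the class \eqref{eq:data}.
In what follows $G(\xi)=(4\pi)^{-1}\e^{-|\xi|^2/4}$ is the profile of the
Lamb-Oseen vortex.

\begin{theorem}\label{thm:main}
There exist nonzero circulations $\Gamma_1,\dots,\Gamma_4$, positive numbers
$T,b,\beta_-,\beta_+$, and two quadruples $a^-,a^+\in\CC^4$, each made of
distinct points, with the following properties. For any $\vartheta\in\RR$, the
curves
\begin{equation}\label{eq:Z}
  Z_j^\vartheta(t) \,=\, \begin{cases}
  (T-t)^{\frac12-i\beta_-}\,a_j^- & \text{if }\, 0\le t\le T\,,\\[1mm]
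  \e^{i\vartheta}\,(t-T)^{\frac12+i\beta_+}\,a_j^+ & \text{if }\, t\ge T\,,
  \end{cases}
\end{equation}
solve \eqref{eq:PV} for $t\neq T$. Let $\omega^\nu$ be the solution of
\eqref{eq:NS}, \eqref{eq:data} with $x_j=Z_j^0(0)$. There are continuous curves
$z_j^\nu$ such that, for any $T_1>0$,
\begin{equation}\label{eq:main}
  \sup_{0<t\le T_1}\biggl\{\Bigl\|\omega^\nu(\cdot,t)-\sum_{j=1}^4
  \frac{\Gamma_j}{\nu t}\,G\Bigl(\frac{\cdot-z_j^\nu(t)}{\sqrt{\nu t}}\Bigr)
  \Bigr\|_{L^1} + \sum_{j=1}^4\bigl|z_j^\nu(t)-Z_j^{\vartheta_\nu}(t)\bigr|
  \biggr\} \,\xrightarrow[\nu\to0]{}\, 0\,,
\end{equation}
where $\vartheta_\nu=b\log(1/\nu)$. In particular, for every $t>T$, the family
$\omega^\nu(\cdot,t)$ has no limit in the sense of distributions as $\nu\to0$. Its
limit points are exactly the pairwise distinct measures
\[
  \omega_\vartheta(t) \,=\, \sum_{j=1}^4\Gamma_j\,\delta\bigl(\cdot-Z_j^\vartheta(t)\bigr)\,,
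  \qquad \vartheta\in[0,2\pi)\,.
\]
\end{theorem}

\begin{remark}
Each $\omega_\vartheta$ is a weak solution of the Euler equations in the
symmetrized formulation of Schochet \cite{Sc}, see \cite{GP}. For $t>T$ these
solutions are rotations of each other, so they cannot be distinguished by a
criterion based on energy or on the Hamiltonian of \eqref{eq:PV}. Selection
survives in a statistical sense: if $\log\nu$ is uniformly distributed in
$[2\log\nu_0,\log\nu_0]$, then \eqref{eq:main} shows that the law of $\omega^\nu$
converges as $\nu_0\to0$ to that of $\omega_\vartheta$ with $\vartheta$ uniformly
distributed on the circle.
\end{remark}

\begin{remark}
Like all data of the form \eqref{eq:data}, ours have infinite kinetic energy, and
Theorem~\ref{thm:main} says nothing about selection in the energy class. For
$N\le2$ the inviscid limit exists for all times by Theorem~\ref{thm:Ga}. The case
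$N=3$ remains open.
\end{remark}

The mechanism can be explained in a few lines. If the vortices are at distances of
order $d$, the deformation of their cores modifies \eqref{eq:PV} by a relative
amount of order $(\nu t)^2/d^4$. Along a collapsing solution this is of order one
only when $d\approx\sqrt{\nu t}$, at which point the cores overlap and no
description of the flow is available. Suppose however that the collapse is strongly
unstable, so that a perturbation of its shape grows like $d^{-n}$ with $n$ large.
The correction of size $\nu^2$ received at early times then stops the collapse at
the scale $d\approx\nu^{2/n}$, while the cores are still thin. If the configuration
bounces back, the total angle by which it has turned on its way down and up is
proportional to $\log(1/\nu)$.

To make this rigorous we need a law of motion whose error is smaller than the
correction itself, in a regime where the vortices come together. The correction is
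\begin{equation}\label{eq:Q}
  Q_j(z) \,=\, i\pi\alpha\sum_{k\neq j}\frac{\gamma_k}{(\bar z_j-\bar z_k)^3}
  \Bigl(\frac{S_j}{\gamma_j}+\frac{S_k}{\gamma_k}\Bigr)\,, \qquad
  S_j \,=\, \sum_{k\neq j}\frac{\gamma_k}{(z_j-z_k)^2}\,,
\end{equation}
where $\alpha>0$ is the universal constant of Lemma~\ref{lem:Lambda}. The
centers $z_j(t)$ and the rescaled profiles $\Omega^j$ of the viscous vortices are
defined in Section~\ref{ssec21}.

\begin{theorem}\label{thm:law}
There exists an absolute constant $\kappa\in(0,1/4)$ with the following property.
Given data \eqref{eq:data} and $T_1>0$, there exist $C,\nu_0>0$ such that, if
$\nu\le\nu_0$, $t_*\le T_1$ and
\begin{equation}\label{eq:sep}
  \min_{j\neq k}|z_j(t)-z_k(t)| \,\ge\, \nu^\kappa \qquad\text{for all }\, t\in[0,t_*]\,,
\end{equation}
then for all $t\in(0,t_*]$ and all $j$ we have
\begin{equation}\label{eq:law}
  \|\Omega^j(\cdot,t)-G\|_{L^1} \,\le\, C\nu^{3/4}\,, \qquad
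  \bigl|\dot z_j-V_j(z)-(\nu t)^2Q_j(z)\bigr| \,\le\, C\nu^{9/4}\,.
\end{equation}
\end{theorem}

The proof of Theorem~\ref{thm:law} follows the method used by Dolce and Gallay
\cite{DG} for a translating dipole, which goes back to Gallay and \v Sver\'ak
\cite{GS1,GS2}. One expands the profiles in self-similar variables, and one measures
the remainder by a quadratic form of Arnold type, built from the approximate
functional relation between the vorticity and the stream function of the deformed
core. In our situation the external strain is large and unsteady, but the same
construction removes it from the energy estimate. As a result there is no
Gr\"onwall factor involving the strain, and $\kappa$ does not depend on the
configuration. This is essential, because we choose the instability exponent $n$
{\em after} $\kappa$. For a dipole, \eqref{eq:Q} reduces to the speed correction
computed in \cite{HNF} and justified in \cite{DG}.

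The second ingredient is finite-dimensional. In Section~\ref{sec:orbit} we construct
an orbit of the four-vortex system that leaves a self-similar collapse along its
most unstable direction and converges to a stable self-similar expansion. For that
purpose we factor out the size of the configuration, as McGehee did for triple
collisions \cite{McG}. In Section~\ref{sec:proof} we show that the correction
\eqref{eq:Q} drives the viscous vortices along that orbit.

We finally review earlier work. Viscous selection holds for some special flows,
such as shear flows \cite{BTW}. It is known to fail for passive scalars in a
prescribed velocity field \cite{CCS,HT}, and for the three-dimensional
Navier-Stokes equations with forces depending on $\nu$ \cite{BCCDS}. In two
dimensions, non-unique forced Euler solutions are obtained in \cite{ACM} as limits
of viscous flows with perturbed data, and non-uniqueness for the unforced Euler
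equations with $L^p$ vorticity is the subject of the recent preprint \cite{HQSZ}.
Closer to our setting, Dolce and Tirotta \cite{DT} realize the vortex bursts of
Grotto and Pappalettera \cite{GP} as inviscid limits, with an arbitrary orientation,
but their initial data depend on $\nu$. For fixed data, \cite{DT} and Nguyen
\cite{Ng} follow three collapsing vortices until shortly before the collision. The
behavior at later times, which is mentioned as unknown and left aside in \cite{DG},
is not reached in these works. Other regularizations of the three-vortex collapse
are studied in \cite{GoS,GRV}, and the idea that a regularized self-similar
singularity can produce a family of limits, depending periodically on the logarithm
of the parameter, appears for model ODEs in \cite{DM}. To our knowledge,
Theorem~\ref{thm:main} gives the first description of the inviscid limit of
\eqref{eq:NS}, \eqref{eq:data} beyond the range of Theorem~\ref{thm:Ga}, and the
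first example in this class where the limit does not exist.

\section{The rescaled vortices and their approximation}\label{sec:frame}

In this section we write the equation satisfied by each vortex core, we recall the
linear results that we need, and we construct an approximate solution.

\subsection{Self-similar variables}\label{ssec21}

We use the following facts from \cite{GG}, see also \cite{Ga}. The solution of
\eqref{eq:NS}, \eqref{eq:data} is a sum $\omega=\sum_j\omega_j$, where
$\omega_j/\Gamma_j$ is a smooth probability density solving the linear equation
$\partial_tf+u\cdot\nabla f=\nu\Delta f$ with initial value $\delta(\cdot-x_j)$.
For fixed $\nu$, the function
$\xi\mapsto\nu t\,\omega_j(x_j+\sqrt{\nu t}\,\xi,t)/\Gamma_j$ is bounded by
$C_\nu\e^{-|\xi|^2/5}$ and converges to $G$ in $L^1$ as $t\to0$. Moreover
$\|\omega_j\|_{L^\infty}\le C|\Gamma_j|/(\nu t)$ with a universal constant \cite{CL}.

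Let $u_j$ be the velocity field generated by $\omega_j$. We set $\eps=\sqrt{\nu t}$ and
\[
  z_j(t) \,=\, \frac{1}{\Gamma_j}\int x\,\omega_j(x,t)\dd x\,, \qquad
  \omega_j(x,t) \,=\, \frac{\Gamma_j}{\eps^2}\,\Omega^j\Bigl(\frac{x-z_j(t)}{\eps},t\Bigr)\,,
\]
so that $\Omega^j$ is a centered probability density. Since the Biot-Savart kernel
is odd, we have
\begin{equation}\label{eq:zdot}
  \dot z_j \,=\, \sum_{k\neq j}\int u_k(z_j+\eps\xi,t)\,\Omega^j(\xi,t)\dd\xi\,,
  \qquad \sum_j\Gamma_j\dot z_j \,=\, 0\,.
\end{equation}
We often drop the index $j$. We write $\{f,g\}=\nabla^\perp f\cdot\nabla g$ and
$\cL=\Delta+\frac12\xi\cdot\nabla+1$, and $\Delta^{-1}$ is the convolution with
$(2\pi)^{-1}\log|\xi|$. If $\delta=\nu/\Gamma_j$ and $\Psi=\Delta^{-1}\Omega$, then
\begin{equation}\label{eq:Om}
  \delta\,(t\partial_t-\cL)\Omega+\{\Psi+h,\Omega\} \,=\, 0\,, \qquad
  \nabla^\perp h \,=\, \frac{\eps}{\Gamma_j}\Bigl(\sum_{k\neq j}u_k(z_j+\eps\xi,t)-\dot z_j\Bigr)\,.
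\end{equation}
All profiles are bounded in $L^1\cap L^\infty$, hence $|\nabla\Psi|+|\nabla h|\le C$
uniformly in $\nu$ and $t$. The moments $J_n=\int|\xi|^n\Omega\dd\xi$ therefore
satisfy $t\dot J_n\le n^2J_{n-2}-\frac n2J_n+Cn\nu^{-1}J_{n-1}$ for $n\ge2$. As they
are bounded near $t=0$, we obtain for $\nu\le1$ the crude estimates
\begin{equation}\label{eq:crude}
  \int\jx^n\,\Omega\dd\xi \,\le\, C_n\nu^{-n}\,, \qquad n\ge0\,, \qquad
  \jx=(1+|\xi|^2)^{1/2}\,.
\end{equation}

\subsection{Operators and quadratic forms}\label{ssec22}

Let $\Psi_0=\Delta^{-1}G$. We define smooth radial functions $A$ and $B$ by
\begin{equation}\label{eq:AB}
  \nabla\Psi_0 \,=\, -A\nabla G\,, \qquad \nabla A \,=\, B\nabla G\,, \qquad
  \text{so that}\quad A(\xi) \,=\, \frac{4}{|\xi|^2}\bigl(\e^{|\xi|^2/4}-1\bigr)\,.
\end{equation}
The linearization of the advection term at $G$ is
\begin{equation}\label{eq:Lam}
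  \Lambda f \,=\, \{\Psi_0,f\}+\{\Delta^{-1}f,G\} \,=\, \{Af+\Delta^{-1}f,G\}\,.
\end{equation}
In polar coordinates $\xi=r\e^{i\theta}$, let $\cZ_n$ be the space of all functions
$f=f_1(r)\cos n\theta+f_2(r)\sin n\theta$ such that $f/G$ is smooth and has
polynomial growth together with all its derivatives. It is preserved by $\cL$.

\begin{lemma}\label{lem:Lambda}{\bf\cite{Ga,DG}}
If $n\ge2$, the operator $\Lambda:\cZ_n\to\cZ_n$ is bijective. The solution
$f\in\cZ_2$ of $\Lambda f+\{\frac1{4\pi}\Re\xi^2,G\}=0$ has the form
$f=-\mathsf{w}(r)\cos2\theta$ with $\mathsf{w}>0$. In particular
$\alpha:=\int_0^\infty r^3\mathsf{w}(r)\dd r>0$.
\end{lemma}

If $p$ is a positive, locally Lipschitz weight, we denote
\begin{equation}\label{eq:D}
  \cD_p[f] \,=\, \int\Bigl(p|\nabla f|^2+f\,\nabla f\cdot\nabla p+
  \bigl(\tfrac14\,\xi\cdot\nabla p-\tfrac12\,p-1\bigr)f^2\Bigr)\dd\xi\,.
\end{equation}
When $\int f\dd\xi=0$, an integration by parts gives
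$\cD_p[f]=-\langle\cL f,pf+\Delta^{-1}f\rangle$, where the bracket is the scalar
product of $L^2$. Let $m[f]=|\int f\dd\xi|+|\int\xi f\dd\xi|$. The next two
inequalities are Propositions~4.5 and~4.14 in \cite{GS2}, and rest on \cite{GS1}.

\begin{lemma}\label{lem:GS}{\bf\cite{GS1,GS2}}
There exist $c,C>0$ such that, whenever the integral on the right-hand side is finite,
\begin{align}
  \int Af^2\dd\xi+\langle\Delta^{-1}f,f\rangle \,&\ge\, c\int Af^2\dd\xi-C\,m[f]^2\,,\label{eq:GS1}\\
  \cD_A[f] \,&\ge\, c\int A\bigl(|\nabla f|^2+\jx^2f^2\bigr)\dd\xi-C\,m[f]^2\,.\label{eq:GS2}
\end{align}
\end{lemma}

\subsection{The approximate solution}\label{ssec23}

As in \cite{Ga,DG}, we replace the other vortices by point vortices and we expand
their stream function around $z_j$. This gives
\[
  h_\app \,=\, \sum_{n=2}^4\eps^nH_n\,, \qquad
  H_n(\xi) \,=\, \frac{(-1)^{n-1}}{2\pi n}\sum_{k\neq j}\frac{\gamma_k}{\gamma_j}
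  \Re\frac{\xi^n}{(z_j-z_k)^n}\,.
\]
For $n=2,3$ we define $\Omega_n\in\cZ_n$ by $\Lambda\Omega_n+\{H_n,G\}=0$, and we set
$\Phi_2=\Delta^{-1}\Omega_2+H_2$. By \eqref{eq:Lam} the function $A\Omega_2+\Phi_2$ is
radial, and it vanishes because its angular average does. Since
$H_2=-(4\pi\gamma_j)^{-1}\Re(S_j\xi^2)$, Lemma~\ref{lem:Lambda} and rotation invariance
give $\Omega_2=\gamma_j^{-1}\mathsf{w}(r)\Re(S_j\e^{2i\theta})$. Thus
\begin{equation}\label{eq:Om2}
  \Phi_2 \,=\, -A\Omega_2\,, \qquad \int\bar\xi^{\,2}\,\Omega_2\dd\xi \,=\, \pi\alpha\,\frac{S_j}{\gamma_j}\,.
\end{equation}
In particular $\{\Phi_2,\Omega_2\}=-\frac12\{A,\Omega_2^2\}$ belongs to $\cZ_4$. We can
therefore define $\Omega_4\in\cZ_4$ and $\hat\Omega_2\in\cZ_2$ by
\[
  \Lambda\Omega_4+\{H_4,G\}+\{\Phi_2,\Omega_2\} \,=\, 0\,, \qquad
  \Lambda\hat\Omega_2+\bigl(1+t\,V(z)\cdot\nabla_z-\cL\bigr)\Omega_2 \,=\, 0\,,
\]
where $\nabla_z$ acts on the positions $z_1,\dots,z_N$. Our approximate solution is
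\[
  \Omega_\app \,=\, G+\eps^2\Omega_2+\eps^3\Omega_3+\eps^4\Omega_4+\delta\eps^2\hat\Omega_2\,,
  \qquad \Psi_\app \,=\, \Delta^{-1}\Omega_\app\,.
\]
It has unit mass and zero first moments. By construction, the terms of order
$\eps^2$, $\eps^3$, $\eps^4$ and $\delta\eps^2$ cancel in the remainder
\begin{equation}\label{eq:R}
  \cR \,=\, \delta\,(t\partial_t-\cL)\Omega_\app+\{\Psi_\app+h_\app,\Omega_\app\}\,,
\end{equation}
and each term that is left contains a factor $\eps^5$, $\delta\eps^3$,
$\delta^2\eps^2$ or $\delta\eps^2(\dot z-V(z))$.

If we write $\Psi_0=-F_0(G)$, then $A=F_0'(G)$ and $B=F_0''(G)$. The weight
$F_0'(\Omega_\app)$ suggested by Arnold's theory is thus equal, to second order, to
\[
  \tilde A \,=\, A+\eps^2A_2\,, \qquad A_2 \,=\, B\Omega_2\,.
\]
The functional relation will be used through the two identities
\begin{equation}\label{eq:cancel}
  \nabla\Phi_2+A\nabla\Omega_2+A_2\nabla G \,=\, 0\,, \qquad
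  \{\Psi_0,A_2\}+\{\Phi_2,A\} \,=\, 0\,.
\end{equation}
Indeed, by \eqref{eq:AB} and \eqref{eq:Om2}, the left-hand sides are
$-\Omega_2\nabla A+\Omega_2B\nabla G$ and $-A\{A,\Omega_2\}-A\{\Omega_2,A\}$.

\section{Correction to the law of motion}\label{sec:law}

This section contains the proof of Theorem~\ref{thm:law}. We assume \eqref{eq:sep}
and we take $\nu$ small. The perturbation $w=\Omega-\Omega_\app$ satisfies $m[w]=0$ and,
with $\varphi=\Delta^{-1}w$,
\begin{equation}\label{eq:w}
  \delta\,(t\partial_t-\cL)w+\{\Psi+h,w\}+\{\varphi,\Omega_\app\}+\cR+\{h-h_\app,\Omega_\app\} \,=\, 0\,.
\end{equation}

The constants $c,C$ may depend on the data and on $T_1$, but not on $\nu$ or $t$. We
write $f\lesssim g$ if $f\le C\nu^{-M\kappa}g$, where $M\ge1$ is an {\em absolute}
constant. We use the same letter for powers of $\jx$, and we take $M$ larger than the
finitely many absolute exponents that occur below. For instance, the profiles of
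Section~\ref{ssec23} are linear combinations of finitely many universal functions,
with coefficients $\lesssim1$, so that they are $\lesssim\jx^MG$. We then fix
\[
  \kappa \,=\, \frac1{16M}\,, \qquad \sigma \,=\, \frac1{4M}\,, \qquad L \,=\, \eps^{-\sigma}\,.
\]
Since $\eps^2\le T_1\nu$, we have $4\eps L\le\nu^\kappa/2$, and
\begin{equation}\label{eq:rule}
  f \,\lesssim\, \jx^M \quad\text{implies}\quad f \,\le\, \eps^{-1/2} \quad\text{for }\, |\xi|\le2L\,.
\end{equation}
A quantity is $\cO(\eps^\infty)$ if it is bounded by $C_n\eps^n$ for all $n$. This
property is preserved under multiplication by $\nu^{-1}\le T_1\eps^{-2}$.

\subsection{The weighted norm}

By \eqref{eq:rule} we have
\begin{equation}\label{eq:AA}
  |\tilde A-A|+|\nabla(\tilde A-A)| \,\le\, \eps A \qquad\text{for }\, |\xi|\le2L\,.
\end{equation}
The inner region $\mathrm{I}=\{|\xi|<2L:\tilde A(\xi)<\e^{L^2/4}\}$ therefore contains the
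disk $|\xi|\le L$ and is contained in the disk $|\xi|\le3L/2$. We define a Lipschitz
weight by $p=\tilde A$ in $\mathrm{I}$ and $p=\e^{L^2/4}$ outside $\mathrm{I}$. It satisfies
$\frac12\min(A,\e^{L^2/4})\le p\le2A$. This is the weight of \cite{DG} without its third
region, which \eqref{eq:crude} makes unnecessary. Let
\[
  \|w\|^2 \,=\, \int p\,w^2\dd\xi\,, \qquad
  \|w\|_1^2 \,=\, \int p\,\bigl(|\nabla w|^2+w^2+\mathbf{1}_{\mathrm{I}}|\xi|^2w^2\bigr)\dd\xi\,.
\]
By the facts recalled in Section~\ref{ssec21}, the norm $\|w\|$ is continuous in time and
tends to zero as $t\to0$. We work on the largest interval $(0,t_{**}]\subset(0,t_*]$ where
\begin{equation}\label{eq:boot}
  \|w^j\| \,\le\, \nu^{5/4}\,, \qquad j=1,\dots,N\,.
\end{equation}

\begin{lemma}\label{lem:tail}
For any $n\ge0$ we have
\begin{equation}\label{eq:tail}
  \int_{|\xi|\ge L/4}\jx^n|w|\dd\xi \,=\, \cO(\eps^\infty)\,, \qquad
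  \int\jx^n|w|\dd\xi \,\le\, C_n\|w\|+\cO(\eps^\infty)\,.
\end{equation}
Moreover $\jx^{-1}|\varphi|\le C\|w\|+\cO(\eps^\infty)$ and
$|\nabla\varphi|\le C\min(1,\|w\|_1)+\cO(\eps^\infty)$.
\end{lemma}

\begin{proof}
By H\"older's inequality, the first integral is at most
$C\|w\|_{L^2(|\xi|\ge L/4)}^{1/2}\|\jx^{2n+2}w\|_{L^1}^{1/2}$. Here the first factor is
$\cO(\eps^\infty)$ because $p\ge\e^{L^2/100}$ for $|\xi|\ge L/4$, and the second one is bounded
by a power of $1/\nu$ in view of \eqref{eq:crude}. For $|\xi|\le L/4$ we have $p\ge A/2$, and
the Cauchy-Schwarz inequality gives the second estimate. The last assertions follow from
\[
  |\varphi| \,\le\, C\jx\bigl(\|w\|_{L^2}+\|\jx w\|_{L^1}\bigr)\,, \qquad
  |\nabla\varphi| \,\le\, C\bigl(\|w\|_{L^1}+\|w\|_{L^4}\bigr)\,,
\]
since $w$ is bounded in $L^1\cap L^\infty$ and $H^1(\RR^2)\subset L^4(\RR^2)$.
\end{proof}

\subsection{The external field}

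We denote by $q_j=\int\bar\xi^{\,2}\,\Omega^j\dd\xi$ the quadrupole moment of the $j$-th vortex.

\begin{lemma}\label{lem:ext}
We have $\int\jx^5|\Omega^j-G|\dd\xi\lesssim\nu$ and
\begin{align}
  \Bigl|\dot z_j-V_j(z)-\eps^2\sum_{k\neq j}\frac{i\gamma_k(q_j+q_k)}{(\bar z_j-\bar z_k)^3}\Bigr|
  \,&\lesssim\, \eps^3\nu\,,\label{eq:speed}\\
  |\nabla(h-h_\app)| \,&\lesssim\, \eps^3\nu\jx^4 \qquad\text{for }\, |\xi|\le2L\,.\label{eq:h}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:boot} and \eqref{eq:tail}. Since $G$ is radial, it
implies $|\int\bar\xi^{\,n}\Omega^j\dd\xi|\lesssim\nu$ for $n=2,3,4$, whereas this integral
vanishes for $n=1$. Let $x=z_j+\eps\xi$ with $|\xi|\le2L$, and $k\neq j$. In the formula
\[
  u_k(x) \,=\, i\gamma_k\int\frac{\Omega^k(\xi')}{\bar x-\bar z_k-\eps\bar\xi'}\dd\xi'\,,
\]
the region $|\xi'|\ge L$ contributes $\cO(\eps^\infty)$, because $\Omega^k$ is bounded and has
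mass $\cO(\eps^\infty)$ there. For $|\xi'|\le L$ we expand the kernel to fourth order in
$\eps\bar\xi'$. As $\eps^5\le T_1\eps^3\nu$, we obtain
\[
  \Bigl|u_k(x)-\frac{i\gamma_k}{\bar x-\bar z_k}-\frac{i\gamma_k\eps^2q_k}{(\bar x-\bar z_k)^3}\Bigr|
  \,\lesssim\, \eps^3\nu\,.
\]
We now expand to fourth order in $\eps\bar\xi$. Inserting the result into \eqref{eq:zdot},
where the region $|\xi|\ge2L$ contributes $\cO(\eps^\infty)$, we get \eqref{eq:speed}.
Inserting it into \eqref{eq:Om}, and using $|\dot z_j-V_j(z)|\lesssim\eps^2\nu$, we get \eqref{eq:h}.
\end{proof}

Since $|\dot z-V(z)|\lesssim\eps^2\nu$, we deduce from \eqref{eq:R} and \eqref{eq:rule} that
\begin{equation}\label{eq:Rest}
  |\cR| \,\lesssim\, \eps^2\nu^{3/2}\jx^MG \quad\text{in }\RR^2\,, \qquad
  |t\partial_tp| \,\le\, \eps p \quad\text{in }\mathrm{I}\,.
\end{equation}

\subsection{The energy functional}

We define
\[
  \cE \,=\, \frac12\|w\|^2+\frac12\langle\varphi,w\rangle\,, \qquad
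  \mathrm{D} \,=\, \cD_p[w]-\frac12\int(t\partial_tp)\,w^2\dd\xi\,.
\]
Testing \eqref{eq:w} against $pw+\varphi$, we find for almost every $t$
\begin{equation}\label{eq:energy}
  t\dot\cE+\mathrm{D} \,=\, -\delta^{-1}(\mathrm{A}+\mathrm{F})\,,
\end{equation}
where
\[
  \mathrm{A} \,=\, \bigl\langle\{\Psi+h,w\}+\{\varphi,\Omega_\app\},pw+\varphi\bigr\rangle\,, \qquad
  \mathrm{F} \,=\, \bigl\langle\cR+\{h-h_\app,\Omega_\app\},pw+\varphi\bigr\rangle\,.
\]

\begin{lemma}\label{lem:coerc}
We have $c\|w\|^2-\cO(\eps^\infty)\le\cE\le\frac12\|w\|^2$ and
$\mathrm{D}\ge c\|w\|_1^2-\cO(\eps^\infty)$.
\end{lemma}

\begin{proof}
The upper bound holds because $\langle\varphi,w\rangle=-\|\nabla\varphi\|_{L^2}^2$. Let
$w_0=\mathbf{1}_{\{|\xi|\le L\}}w$. By Lemma~\ref{lem:tail}, both $m[w_0]$ and
$\langle\varphi,w\rangle-\langle\Delta^{-1}w_0,w_0\rangle=\langle\varphi+\Delta^{-1}w_0,w-w_0\rangle$
are $\cO(\eps^\infty)$. As $\|w\|^2=\|w_0\|^2+\|w-w_0\|^2$, the lower bound on $\cE$ follows from
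\eqref{eq:GS1} applied to $w_0$ and from \eqref{eq:AA}.

To estimate $\mathrm{D}$, we take smooth functions with $\chi_1^2+\chi_2^2=1$ and
$|\nabla\chi_1|+|\nabla\chi_2|\le C/L$, such that $\chi_1=1$ for $|\xi|\le L/4$ and $\chi_1=0$
for $|\xi|\ge L/2$. If $w_1=\chi_1w$ and $w_2=\chi_2w$, then \eqref{eq:D} gives
\[
  \cD_p[w] \,\ge\, \cD_p[w_1]+\cD_p[w_2]-CL^{-2}\|w\|^2\,.
\]
Since $m[w_1]=\cO(\eps^\infty)$, we have $\cD_p[w_1]\ge c\|w_1\|_1^2-\cO(\eps^\infty)$ by
\eqref{eq:GS2} and \eqref{eq:AA}. In the part of $\mathrm{I}$ where $|\xi|\ge L/4$ we have
$\nabla p=p\,(\xi/2+\cO(1))$, so the integrand of $\cD_p[w_2]$ is at least
\[
  p\Bigl(|\nabla w_2|^2-\tfrac12|\xi||w_2||\nabla w_2|+\tfrac18|\xi|^2w_2^2\Bigr)
  -\frac{Cp}{L}\bigl(|\nabla w_2|^2+|\xi|^2w_2^2\bigr)
  \,\ge\, cp\,\bigl(|\nabla w_2|^2+|\xi|^2w_2^2\bigr)\,.
\]
Outside $\mathrm{I}$ the integrand is at least $p(|\nabla w|^2-\frac32w^2)$, but there
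$-\frac12t\partial_tp=\frac\sigma8L^2p\ge3p$. Adding these contributions and using the second
bound in \eqref{eq:Rest}, we obtain the result.
\end{proof}

\subsection{The advection and forcing terms}

The next lemma shows that the large factor $\delta^{-1}$ in \eqref{eq:energy} is harmless.

\begin{lemma}\label{lem:AF}
We have $\nu^{-1}|\mathrm{A}|\le C\nu^{1/4}\|w\|_1^2+\cO(\eps^\infty)$ and
$\nu^{-1}|\mathrm{F}|\lesssim\eps^2\nu^{1/2}\|w\|+\cO(\eps^\infty)$.
\end{lemma}

\begin{proof}
We use $\Psi=\Psi_\app+\varphi$ and the invariance of $\int\{f_1,f_2\}f_3\dd\xi$ under cyclic
permutations. This gives
\[
  \mathrm{A} \,=\, -\frac12\int_{\mathrm{I}}\{\Psi_\app+h,p\}\,w^2\dd\xi
  +\int w\,\nabla^\perp\varphi\cdot\Theta\dd\xi-\frac12\int_{\mathrm{I}}\{\varphi,p\}\,w^2\dd\xi\,,
\]
where $\Theta=\nabla(\Psi_\app+h)+p\nabla\Omega_\app$. In the region $\mathrm{I}$, estimate
\eqref{eq:h} and the definition of $\Omega_\app$ show that
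\[
  \bigl|\nabla(\Psi_\app+h-\Psi_0-\eps^2\Phi_2)\bigr|+A\bigl|\nabla(\Omega_\app-G-\eps^2\Omega_2)\bigr|
  \,\lesssim\, (\eps^3+\nu\eps^2)\jx^M \,\lesssim\, \eps\nu\jx^M\,.
\]
In both $\Theta$ and $\{\Psi_\app+h,p\}$, the terms of order $1$ vanish by \eqref{eq:AB} and
radial symmetry, and those of order $\eps^2$ vanish by \eqref{eq:cancel}. Hence, by \eqref{eq:rule},
\[
  |\Theta|+p^{-1}\bigl|\{\Psi_\app+h,p\}\bigr| \,\le\, \nu\eps^{1/2} \,\le\, C\nu^{5/4}
  \qquad\text{in }\mathrm{I}\,.
\]
Outside $\mathrm{I}$ we have $|\Theta|\lesssim\jx^M$, because $pG$ is bounded. By
Lemma~\ref{lem:tail}, the first two integrals in $\mathrm{A}$ are therefore bounded by
$C\nu^{5/4}\|w\|_1^2+\cO(\eps^\infty)$. As $|\nabla p|\le C\jx p$, the third one is at most
$C\|\nabla\varphi\|_{L^\infty}\|w\|\|w\|_1$, and it obeys the same bound by \eqref{eq:boot}.

By \eqref{eq:h} and \eqref{eq:Rest}, the function $|\cR+\{h-h_\app,\Omega_\app\}|$ is
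$\lesssim\eps^2\nu^{3/2}\jx^MG$ for $|\xi|\le2L$, and it is $\lesssim\jx^MG$ everywhere. The
estimate on $\mathrm{F}$ thus follows from Lemma~\ref{lem:tail}.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:law}}

Combining \eqref{eq:energy} with Lemmas~\ref{lem:coerc} and~\ref{lem:AF} and with Young's
inequality, we find $t\dot\cE\lesssim\eps^4\nu$. Since $\cE\to0$ as $t\to0$ and
$\eps^4=\nu^2t^2$, we deduce that $\cE\lesssim\eps^4\nu$, hence
\begin{equation}\label{eq:wfinal}
  \|w\| \,\lesssim\, \eps^2\nu^{1/2} \,\le\, T_1\nu^{3/2}\,.
\end{equation}
The symbol $\lesssim$ hides at most a factor $C\nu^{-1/16}$, so \eqref{eq:wfinal} improves
\eqref{eq:boot} and $t_{**}=t_*$. The first estimate in \eqref{eq:law} is contained in
Lemma~\ref{lem:ext}. Finally \eqref{eq:Om2}, \eqref{eq:tail} and \eqref{eq:wfinal} give
$|q_j-\pi\alpha\eps^2S_j/\gamma_j|\lesssim\nu^{3/2}$. Inserting this into \eqref{eq:speed}, we
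obtain $|\dot z_j-V_j(z)-\eps^4Q_j(z)|\lesssim\nu^{5/2}$, which implies the second estimate. \qed

\section{The rebound of four point vortices}\label{sec:orbit}

We now construct the configuration of Theorem~\ref{thm:main}. It consists of a slowly
collapsing, nearly equilateral triangle of the type discovered by Gr\"obli \cite{Gr},
together with a weak vortex placed at a hyperbolic stagnation point.

\subsection{Shape variables}

For a small parameter $\eta<0$ we take
\begin{equation}\label{eq:gam}
  \gamma_1=\gamma_2=2\,, \qquad \gamma_3=-\frac{4(1+\eta)}{4+\eta}\,, \qquad \gamma_4=\eta\,,
  \qquad\text{so that}\quad \sum_{j<k}\gamma_j\gamma_k=0\,.
\end{equation}
We write $z_j=\frac12(z_1+z_2)+\ell Y_j$, where $\ell=\frac12(z_1-z_2)$ and $Y=(1,-1,\zeta,y)$.
We call $X=(\zeta,y)\in\CC^2$ the {\em shape} of the configuration. A prime denotes the
derivative with respect to the time $\tau$ defined by ${\rm d}t=|\ell|^2{\rm d}\tau$. Since
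$V_j(z)=V_j(Y)/\bar\ell$, system \eqref{eq:PV} gives
\begin{equation}\label{eq:shape}
  \ell' \,=\, \lambda(X)\,\ell\,, \qquad X' \,=\, F(X)\,,
\end{equation}
where, with all $V_j$ evaluated at $Y$,
\begin{equation}\label{eq:F}
  \lambda \,=\, \tfrac12(V_1-V_2)\,, \qquad
  F \,=\, \bigl(V_j-\tfrac12(V_1+V_2)-\tfrac12(V_1-V_2)Y_j\bigr)_{j=3,4}\,.
\end{equation}
We denote by $P(X)$ the vector field obtained when $V_j$ is replaced by $Q_j$ in the definition
of $F$. In view of \eqref{eq:gam}, the classical first integrals of \eqref{eq:PV} are $\cH$ and
$|\ell|^2\cI$, where
\[
  \cH(X) \,=\, \sum_{j<k}\gamma_j\gamma_k\log|Y_j-Y_k|\,, \qquad
  \cI(X) \,=\, \sum_{j<k}\gamma_j\gamma_k|Y_j-Y_k|^2\,.
\]
In particular $\cI'=-2(\Re\lambda)\,\cI$. An equilibrium of $F$ describes a self-similar
collapse if $\Re\lambda<0$, and a self-similar expansion if $\Re\lambda>0$.

\begin{proposition}\label{prop:orbit}
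Given $n>4$, there exist $\eta<0$ and two equilibria $X^\pm$ of $F$, with
$\cH(X^-)=\cH(X^+)$, such that the following holds.
\begin{itemize}
\item[i)] $\lambda_\pm:=\lambda(X^\pm)=k_\pm(\pm1+2i\beta_\pm)$, where $k_\pm>0$ and $\beta_\pm>0$.
\item[ii)] The eigenvalues of $DF(X^-)$ are $0$, $2k_-$, a negative number, and a number $\mu>nk_-$.
\item[iii)] The spectral projection $v_*$ of $P(X^-)$ onto the eigenspace of $\mu$ is nonzero.
\item[iv)] $\nabla\cH(X^+)\neq0$, and $X^+$ is a hyperbolic sink of $F$ within its level set of $\cH$.
\item[v)] The solution of $X'=F(X)$ such that $X(\tau)=X^-+\e^{\mu\tau}v_*+\cO(\e^{2\mu\tau})$ as
$\tau\to-\infty$ is global and converges to $X^+$ as $\tau\to+\infty$.
\end{itemize}
\end{proposition}

The solution in v) exists and is unique: it is a branch of the strong unstable manifold of
$X^-$. The functions $F,\lambda,\cH,\cI$ are smooth up to $\eta=0$, and we first study that limit.

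\subsection{The restricted problem}

When $\eta=0$, a direct calculation gives
\begin{equation}\label{eq:zero}
  \lambda \,=\, \lambda_0(\zeta) \,:=\, \frac{i\bar\zeta^2}{\bar\zeta^2-1}\,, \qquad
  \zeta' \,=\, \frac{i\bar\zeta\,(3-|\zeta|^2)}{\bar\zeta^2-1}\,, \qquad y' \,=\, f_\zeta(y)\,,
\end{equation}
where
\[
  f_\zeta(y) \,=\, \frac{2i}{\bar y-1}+\frac{2i}{\bar y+1}-\frac{i}{\bar y-\bar\zeta}
  -\lambda_0(\zeta)\Bigl(y+\frac1{\bar\zeta}\Bigr)\,.
\]
Moreover $\cH=4\log2-2\log|\zeta^2-1|$, $\cI=4(3-|\zeta|^2)$ and
$\Re\lambda_0=-\Im(\zeta^2)/|\zeta^2-1|^2$. The circle $|\zeta|^2=3$ consists of self-similar
triangles. The equilateral one, $\zeta_0=i\sqrt3$, rotates rigidly, with $\lambda_0=3i/4$.

By \eqref{eq:Q}, as $\eta\to0$ we have $\eta P(\zeta,y)\to(0,\pi\alpha\,g_\zeta(y))$ locally
uniformly, where
\begin{equation}\label{eq:g}
  g_\zeta(y) \,=\, iS\overline U\,, \qquad S \,=\, \sum_{k=1}^3\frac{\gamma_k}{(y-Y_k)^2}\,, \qquad
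  U \,=\, \sum_{k=1}^3\frac{\gamma_k}{(y-Y_k)^3}\,,
\end{equation}
with $(\gamma_1,\gamma_2,\gamma_3)=(2,2,-1)$. The following elementary lemma is proved in
Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:zeros}
The vector field $f_{\zeta_0}$ has exactly four zeros, all nondegenerate: one center and three
saddles. At each saddle, the vector $g_{\zeta_0}$ does not belong to the stable eigenspace.
\end{lemma}

We choose $\zeta^-$ on the circle $|\zeta|^2=3$, close to $\zeta_0$ and with $\Re\zeta^->0$, and
we set $\zeta^+=-\overline{\zeta^-}$. Then $\Re\lambda_0(\zeta^\pm)=\pm k_0$, where $k_0>0$ tends to
zero as $\zeta^-\to\zeta_0$. Note that $\operatorname{div}f_{\zeta^\pm}=\mp2k_0$. The zeros of $f_\zeta$
stay away from the poles and from infinity when $\zeta$ is near $\zeta_0$. By Lemma~\ref{lem:zeros},
we can therefore fix $\zeta^-$ so that $f_{\zeta^+}$ has a hyperbolic sink $y^+$, and so that the zeros
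of $f_{\zeta^-}$ are one source and three saddles, at each of which the unstable eigenvalue exceeds
$nk_0$ and $g_{\zeta^-}$ has a nonzero unstable component.

\begin{lemma}\label{lem:plane}
The basin of attraction of $y^+$ is unbounded. There is a saddle $y^-$ of $f_{\zeta^-}$ whose two
unstable separatrices both tend to infinity.
\end{lemma}

\begin{proof}
The triangle is stationary in the shape variables. Hence, near a pole $Y_k$ and with $x=y-Y_k$,
\[
  f_{\zeta^\pm} \,=\, \nabla^\perp\bigl(\gamma_k\log|x|+\psi(x)\bigr)\mp k_0x\,,
\]
where $\psi$ is smooth and $\psi=\cO(|x|^2)$. Along the orbits, the function
$W=|x|^2\e^{2\psi/\gamma_k}$ satisfies $W'=\mp2k_0W(1+\cO(|x|^2))$. At infinity we have
$y'/y=-\lambda_0+\cO(1/|y|)$. Both flows are thus complete in the plane with the three poles
removed. They multiply areas by $\e^{\mp2k_0\tau}$, so no invariant set has finite positive area.
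This proves the first assertion.

It also shows that $f_{\zeta^-}$ has no invariant Jordan curve, hence no periodic orbit and no
cycle of connections between saddles. Consequently there is a saddle $y^-$ from which no
connection to a saddle originates. The poles of $f_{\zeta^-}$ are repelling, and any orbit that
goes sufficiently far tends to infinity. If an unstable separatrix of $y^-$ did not tend to
infinity, it would stay in a compact subset of the punctured plane. By the Poincar\'e-Bendixson
theorem and the absence of cycles, it would converge to a zero. That zero can be neither a saddle
nor the source, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:orbit}}

We proceed in three steps.

\medskip\noindent{\it Step 1: The equilibria}. Let $\varrho=|(\zeta^\pm)^2-1|$, which is slightly
smaller than $4$, and $h_0=4\log2-2\log\varrho$. The set $\{|\zeta^2-1|=\varrho,\ |\zeta|^2\le3\}$ is
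the union of two opposite arcs. One of them, denoted by $\cC$, joins $\zeta^-$ to $\zeta^+$ and meets
the circle transversally at these points. Since $\zeta^-$ is close to $\zeta_0$, we may assume that
$\cC$ lies in a small open disk $\cU$ centered at $\zeta_0$, where $\Im\lambda_0>2/3$.

For $\eta=0$, the points $X_0^\pm=(\zeta^\pm,y^\pm)$ are hyperbolic equilibria of $F$ in the
three-dimensional manifold $\{\cH=h_0\}$. Indeed $(\cI,y)$ are local coordinates there, so the
eigenvalues are $\mp2k_0$ and those of $Df_{\zeta^\pm}(y^\pm)$. For small $\eta$ they persist as
equilibria $X^\pm$ in the level set $\{\cH=h_0\}$. At these points $\cI=0$, and $-2\Re\lambda$ is
still an eigenvalue. This gives i), ii) and iv), and iii) follows from \eqref{eq:g}.

As $\eta\to0^-$, the direction $v_*/|v_*|$ has a limit. The strong unstable manifold depends
continuously on $\eta$. Thus, after a time shift, the solution $X=(\zeta,y)$ in v) converges to
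$(\zeta^-,y_0(\tau))$ uniformly on intervals that are bounded from above, where $y_0$ is an unstable
separatrix of $y^-$. Along $X$ we have $\cH=h_0$. We also have $\cI=0$, because the constant
$|\ell|^2\cI$ is $\cO(\e^{(\mu-2k_-)\tau})$ as $\tau\to-\infty$.

\medskip\noindent{\it Step 2: The rebound}. Let $R$ be large. For $\zeta\in\cU$, $|y|\ge R$ and
$|\eta|$ small, the relations $\cI=0$ and $\cH=h_0$ read
\begin{equation}\label{eq:neck1}
  3-|\zeta|^2 \,=\, \tfrac34|\eta||y|^2\bigl(1+\cO(R^{-1}+|\eta|)\bigr)\,, \qquad
  |\zeta^2-1| \,=\, \varrho+\cO\bigl(|\eta|\log|y|\bigr)\,.
\end{equation}
In the same region, \eqref{eq:F} and \eqref{eq:zero} give
\begin{equation}\label{eq:neck2}
  \bigl(\arg(\zeta^2-1)\bigr)' \,=\, \frac{2|\zeta|^2(3-|\zeta|^2)}{|\zeta^2-1|^2}+\cO(|\eta|)\,, \qquad
  \frac{y'}{y} \,=\, -\lambda_0(\zeta)+\cO(R^{-1}+|\eta|)\,.
\end{equation}
The implied constants do not depend on $R$. We fix $R>|y^-|+|y^+|$ so large that, for small
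$|\eta|$, the last error term is smaller than $\min(k_0/2,1/6)$, and \eqref{eq:neck1},
\eqref{eq:neck2} imply
\begin{equation}\label{eq:mono}
  \bigl(\arg(\zeta^2-1)\bigr)' \,\ge\, |\eta|\,, \qquad (\arg y)' \,\le\, -\tfrac12\,.
\end{equation}

By Step~1 and Lemma~\ref{lem:plane}, there is a first time $\tau_1$ at which $|y|=R$. The crossing is
transversal, and $X(\tau_1)$ has a limit as $\eta\to0^-$, with $\zeta(\tau_1)\to\zeta^-$. As long as
$|y|\ge R$, relations \eqref{eq:neck1} show that $|\zeta|^2<3$, that $|y|^2\le C/|\eta|$, and that
$|\zeta^2-1|=\varrho+o(1)$. Hence $\zeta$ stays at distance $o(1)$ from $\cC$, and does not leave $\cU$.
Since $\arg(\zeta^2-1)$ is bounded in $\cU$, it follows from \eqref{eq:mono} that there is a first time
$\tau_2>\tau_1$ at which $|y|=R$ again.

At that time $3-|\zeta|^2=\cO(|\eta|)$, so $\zeta(\tau_2)$ is close to an endpoint of $\cC$. It cannot be
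close to $\zeta^-$, where $|y|$ is strictly increasing by \eqref{eq:neck2}. Therefore
$\zeta(\tau_2)\to\zeta^+$ as $\eta\to0^-$. The second crossing is then transversal too, so that the piece
of orbit between $\tau_1$ and $\tau_2$ depends continuously on $\eta<0$.

\medskip\noindent{\it Step 3: Choice of $\eta$}. On its way from $\zeta^-$ to $\zeta^+$, the point $\zeta$
passes near the middle of $\cC$, where $|y|\ge c|\eta|^{-1/2}$ by \eqref{eq:neck1}. As $y'/y$ is bounded,
we deduce that $\tau_2-\tau_1\to\infty$ as $\eta\to0^-$. By \eqref{eq:mono}, the continuous determination
of $\arg y(\tau_2)$ thus tends to $-\infty$.

By Lemma~\ref{lem:plane}, the basin of $y^+$ contains a point $y_*$ with $|y_*|=R$. The intermediate
value theorem provides a sequence $\eta_m\to0^-$ for which $y(\tau_2)=y_*$, hence
$X(\tau_2)\to(\zeta^+,y_*)$. For $\eta=0$, the orbit of this limit point converges to $X_0^+$, which is a
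hyperbolic sink in $\{\cH=h_0\}$. If $m$ is large, the orbit of $X(\tau_2)$ therefore converges to $X^+$.
This proves v). \qed

\section{The inviscid limit}\label{sec:proof}

In this section we prove Theorem~\ref{thm:main}. We apply Proposition~\ref{prop:orbit} with
$n=8/\kappa$, where $\kappa$ is given by Theorem~\ref{thm:law}. As initial positions $x_j$ we take the
configuration with shape $X^-$, with $\ell=1$, and with $\sum_j\gamma_jx_j=0$. The corresponding solution of
\eqref{eq:PV} is
\begin{equation}\label{eq:t0}
  X=X^-\,, \qquad \ell=\e^{\lambda_-\tau}\,, \qquad t=t_0(\tau):=T\bigl(1-\e^{-2k_-\tau}\bigr)\,,
  \qquad T:=\frac1{2k_-}\,.
\end{equation}
It has the form \eqref{eq:Z} for $t<T$, which defines $a^-$.

\subsection{The perturbed shape equations}

From now on $X,\ell,\tau$ refer to the centers $z_j=z_j^\nu$ of the viscous vortices. Since
$\sum_j\gamma_jz_j=0$ by \eqref{eq:zdot}, we have $z_j=\ell\,\hat Y_j(X)$, where
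$\hat Y_j=Y_j-\sum_k\gamma_kY_k/\sum_k\gamma_k$. We introduce
\[
  \tau_\nu \,=\, \frac2\mu\log\frac1\nu\,, \qquad s \,=\, \tau-\tau_\nu\,, \qquad
  \rho \,=\, s-\frac{k_-}{k_+}\,\tau_\nu\,.
\]
We fix an arbitrary $\rho_1>0$ and we consider the range $\tau\ge0$, $\rho\le\rho_1$. Its length is
$\cO(\log(1/\nu))$.

Let $X_*$ be the time translate of the solution in Proposition~\ref{prop:orbit}~v) for which
\begin{equation}\label{eq:Xstar}
  X_*(s) \,=\, X^-+c_*\e^{\mu s}v_*+\cO(\e^{2\mu s}) \quad\text{as }s\to-\infty\,, \qquad
  c_* \,=\, \int_0^\infty\e^{-(\mu-4k_-)\tau}\,t_0(\tau)^2\dd\tau \,>\, 0\,.
\end{equation}
Let $\cK$ be a compact neighborhood of the closure of its orbit, containing no collision. We call an
interval $[0,\tau]$ {\em admissible} if on that interval
\[
  X\in\cK\,, \qquad t\le T_1\,, \qquad \nu^{\kappa/2}\le|\ell|\le T_1\,,
\]
where the large constant $T_1$ will depend only on $\rho_1$ and $X_*$. For small $\nu$, condition
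\eqref{eq:sep} holds on any admissible interval. As $Q_j(z)=|\ell|^{-4}Q_j(Y)/\bar\ell$,
Theorem~\ref{thm:law} then gives
\begin{equation}\label{eq:pert}
  X' \,=\, F(X)+\frac{\nu^2t^2}{|\ell|^4}\,P(X)+\cO(\nu^{9/4}) \,=\, F(X)+\cO(\nu)\,, \qquad
  (\log\ell)' \,=\, \lambda(X)+\cO(\nu)\,.
\end{equation}

Let $\phi$ be the primitive of $\lambda(X_*)$ such that $\phi(s)-\lambda_-s\to0$ as $s\to-\infty$. Since
$X_*$ converges exponentially to $X^+$, the difference $\phi(s)-\lambda_+s$ has a limit $\phi_+$ as
$s\to+\infty$.

\begin{lemma}\label{lem:shadow}
If $T_1$ is large and $\nu$ is small, the whole range $\tau\ge0$, $\rho\le\rho_1$ is admissible.
Uniformly in that range, we have as $\nu\to0$
\begin{equation}\label{eq:shadow}
  X(\tau) \,=\, X_*(s)+o(1)\,, \qquad \log\ell(\tau) \,=\, \lambda_-\tau_\nu+\phi(s)+o(1)\,.
\end{equation}
\end{lemma}

\begin{proof}
We argue on the largest admissible interval.

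\medskip\noindent{\it Step 1: Departure}. Let $\mathsf{J}=DF(X^-)$ and $\tilde X=X-X^-$. Note that
$\|\e^{\tau\mathsf{J}}\|\le C\e^{\mu\tau}$ for $\tau\ge0$, and that $\nu^2\e^{\mu\tau}=\e^{\mu s}$. As long as
$\tilde X$ is small, \eqref{eq:pert} gives
\begin{equation}\label{eq:Duh}
  \tilde X(\tau) \,=\, \int_0^\tau\e^{(\tau-\tau')\mathsf{J}}\Bigl(\frac{\nu^2t^2}{|\ell|^4}P(X)
  +\cO\bigl(\nu^{9/4}+|\tilde X|^2\bigr)\Bigr)(\tau')\dd\tau'\,.
\end{equation}
Assume that $|\tilde X|\le C_1\e^{\mu s}$ and $|\log\ell-\lambda_-\tau|\le1$ up to some time. Since $\mu>4k_-$,
we deduce from \eqref{eq:Duh} and \eqref{eq:pert} that
\[
  |\tilde X| \,\le\, C_0\e^{\mu s}+C_0C_1^2\e^{2\mu s}\,, \qquad
  |\log\ell-\lambda_-\tau| \,\le\, C_0C_1\e^{\mu s}+\cO(\nu\tau)\,,
\]
where $C_0$ is independent of $C_1$. Taking $C_1=3C_0$, we see by continuity that these bounds hold for all
$s\le-s_0$, if $s_0$ is large enough.

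For fixed $\tau'$, the triple $(X,\ell,t)(\tau')$ thus converges to \eqref{eq:t0} as $\nu\to0$. Moreover
$\e^{-\mu\tau}\e^{(\tau-\tau')\mathsf{J}}P(X^-)\to\e^{-\mu\tau'}v_*$ as $\tau\to\infty$. By dominated convergence
in \eqref{eq:Duh}, we obtain for fixed $s\le-s_0$
\[
  \tilde X(\tau_\nu+s) \,=\, \e^{\mu s}\bigl(c_*v_*+o(1)\bigr)+\cO(\e^{2\mu s})\,,
\]
where the last term is uniform in $\nu$ and $s$. The functions $X(\tau_\nu+\cdot)$ are equicontinuous. Any of
their limit points solves $X'=F(X)$ and satisfies \eqref{eq:Xstar}, hence is equal to $X_*$. By continuous
dependence, $X(\tau_\nu+\cdot)$ converges to $X_*$ uniformly on compact subsets of $\RR$.

\medskip\noindent{\it Step 2: Capture}. By \eqref{eq:pert} we have $\cH(X)-\cH(X^+)=\cO(\nu\log(1/\nu))$. Near
$X^+$ we complete $\cH$ to a system of coordinates $(\cH,\Xi)$, with $\Xi(X^+)=0$. By
Proposition~\ref{prop:orbit}~iv),
\[
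  \Xi' \,=\, \mathsf{J}_+\Xi+\cO\bigl(|\Xi|^2+\nu\log(1/\nu)\bigr)\,,
\]
where all eigenvalues of $\mathsf{J}_+$ have negative real part. By Step~1, $\Xi$ is small at some large fixed
value of $s$. From then on we thus have $|X-X^+|\le C\e^{-cs}+C\nu\log(1/\nu)$.

\medskip\noindent{\it Step 3: Admissibility}. Altogether $|X(\tau_\nu+s)-X_*(s)|$ tends to zero locally
uniformly, and is bounded by $C\e^{-c|s|}+C\nu\log(1/\nu)$ on an interval of length $\cO(\log(1/\nu))$. Its
supremum and its integral therefore tend to zero. Integrating the equation for $\log\ell$, we obtain
\eqref{eq:shadow}. In particular
\begin{equation}\label{eq:size}
  c\,\e^{-k_-\tau_\nu} \,\le\, |\ell| \,\le\, C\bigl(\e^{-k_-\tau}+\e^{k_+\rho}\bigr)\,,
\end{equation}
with constants depending only on $\phi$. Since $\mu>8k_-/\kappa$, we have $\e^{-k_-\tau_\nu}\ge\nu^{\kappa/4}$.
Moreover $|\ell|$ and $t=\int_0^\tau|\ell|^2\dd\tau'$ are bounded independently of $\nu$ and $T_1$. If $T_1$ is
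large and $\nu$ is small, none of the constraints defining admissibility is thus saturated, and the
largest admissible interval is the whole range.
\end{proof}

\subsection{Conclusion of the proof}

By Proposition~\ref{prop:orbit}~i) we have
\[
  \lambda_-\tau_\nu+\lambda_+s \,=\, i\vartheta_\nu+\lambda_+\rho\,, \qquad\text{where}\quad
  \vartheta_\nu \,=\, b\log\frac1\nu\,, \quad b \,=\, \frac{4k_-(\beta_-+\beta_+)}{\mu} \,>\, 0\,.
\]
We fix a large number $\rho_0$ and we distinguish three periods. For $\tau\le\rho_0$, the triple $(X,\ell,t)$
converges to \eqref{eq:t0}. For $\tau\ge\rho_0$ and $\rho\le-\rho_0$, estimate \eqref{eq:size} shows that $|z_j|$
and $|t-T|$, hence also $|Z_j^{\vartheta_\nu}(t)|$, are bounded by $C\e^{-c\rho_0}+o(1)$. Finally, for
$-\rho_0\le\rho\le\rho_1$, we deduce from \eqref{eq:shadow}, \eqref{eq:size} and dominated convergence that
\[
  X \to X^+\,, \qquad \e^{-i\vartheta_\nu}\ell \to \e^{\phi_++\lambda_+\rho}\,, \qquad
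  t \to T+\frac{1}{2k_+}\,\e^{2\Re\phi_++2k_+\rho}\,,
\]
uniformly in $\rho$. Eliminating $\rho$, we find $z_j=\e^{i\vartheta_\nu}(t-T)^{\frac12+i\beta_+}a_j^++o(1)$, where
$a^+$ is a fixed nonzero multiple of $\hat Y(X^+)$. The limiting curves satisfy \eqref{eq:shape}, hence
\eqref{eq:PV}.

As $\rho_0$ and $\rho_1$ are arbitrary, we conclude that $z_j^\nu-Z_j^{\vartheta_\nu}\to0$ uniformly on bounded
time intervals. Together with the first estimate in \eqref{eq:law}, this proves \eqref{eq:main}. The angle
$\vartheta_\nu$ takes every value modulo $2\pi$ along a suitable sequence $\nu\to0$, so the limit points of
$\omega^\nu(\cdot,t)$ are exactly the measures $\omega_\vartheta(t)$. For $t>T$ these are pairwise distinct,
because each of the circulations $\Gamma_3,\Gamma_4$ differs from the three others and $a_3^+,a_4^+$ are not
both zero. The proof of Theorem~\ref{thm:main} is complete. \qed

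\appendix

\section{Stagnation points of the equilateral triangle}\label{sec:app}

We prove here Lemma~\ref{lem:zeros}. Its statement is invariant under direct similarities, and the
substitution $y=i(1+2v)/\sqrt3$ places the vortices of strengths $2,2,-1$ at the points
$\e^{\pm2i\pi/3}$ and $1$. The equation $y'=f_{\zeta_0}(y)$ becomes
\[
  v' \,=\, \frac{3i}{4}\Bigl(\frac{3(\bar v^2-\bar v-1)}{\bar v^3-1}-1-v\Bigr)\,.
\]
Let $S$, $U$ and $g=iS\overline U$ be as in \eqref{eq:g}, but computed in the variable $v$. The linearized
equation at a zero is $\xi'=-\frac{3i}4(\xi+\overline S\bar\xi)$. It is a center if $|S|<1$ and a saddle if
$|S|>1$. It conserves the quadratic form
\[
  \mathsf{q}(\xi) \,=\, |\xi|^2+\Re(S\xi^2)\,,
\]
which therefore vanishes on the stable eigenspace of a saddle. So it is sufficient to check that
$\mathsf{q}(g)\neq0$ at each saddle. The zeros are the solutions of
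\begin{equation}\label{eq:stag}
  v^3\bar v+v^3-3v^2+3v-\bar v+2 \,=\, 0\,.
\end{equation}

\subsection{Real zeros}

The polynomial $v^4+v^3-3v^2+2v+2$ is positive for $v\ge0$, since both $v^3+2v$ and $v^4+2$ are at least
$2\sqrt2\,v^2$. It has at most two negative roots by Descartes' rule. Its values at $-3,-2,-1,-\frac12$ are
$23,-6,-3,\frac3{16}$, so it has one root in $(-3,-2)$ and one in $(-1,-\frac12)$. With $x=v+\frac12$ we have
\[
  S \,=\, \frac{4(x^2-\frac34)}{(x^2+\frac34)^2}-\frac1{(v-1)^2}\,, \qquad
  U \,=\, \frac{4x(x^2-\frac94)}{(x^2+\frac34)^3}-\frac1{(v-1)^3}\,.
\]
On $(-3,-2)$ we find $-\frac19<S<\frac23$, so the first root is a center. On $(-1,-\frac12)$ we find $S<-2$ and
$U>0$. The second root is thus a saddle at which $g$ is nonzero and purely imaginary, and
$\mathsf{q}(g)=(1-S)|g|^2>0$.

\subsection{Nonreal zeros}

Let $\Sigma=v+\bar v$ and $\Pi=|v|^2$. If $v\neq\bar v$, the imaginary and real parts of \eqref{eq:stag} give
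\[
  \Pi(\Sigma-1)+\Sigma^2-3\Sigma+4 \,=\, 0\,, \qquad
  \Sigma^3-3\Sigma^2+2\Sigma+4+\Pi(\Sigma^2-3\Sigma+6)-2\Pi^2 \,=\, 0\,.
\]
With $r=1-\Sigma$, the first equation means that $r\neq0$ and $\Pi=r+1+2/r$. The second one then reduces to
$4r-8/r^2=0$. Hence $r=2^{1/3}$, and there is exactly one pair of conjugate zeros, given by
\[
  \Re v \,=\, \tfrac12\bigl(1-2^{1/3}\bigr)\,, \qquad |v|^2 \,=\, 1+2^{1/3}+2^{2/3}\,.
\]
The numbers $|S|$ and $\mathsf{q}(g)$ are the same at both points. At the upper one we have, with errors smaller
than $10^{-3}$,
\[
  v \,=\, -0.1300+1.9571\,i\,, \qquad S \,=\, -1.3363-1.1496\,i\,, \qquad U \,=\, -1.2063+0.8075\,i\,.
\]
It follows that $|S|>1.7$, $|g|^2<6.7$ and $\Re(Sg^2)<-11.2$. These two zeros are therefore saddles with
$\mathsf{q}(g)<0$. \qed

\end{document}
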